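\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\Mob}{\mbox{\rm M\"ob}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\re}{{\rm Re}\,}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Royden's theorem for subspaces]{Royden's theorem for the BMO, VMO, chord-arc, and other Teichm\"uller spaces defined by regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Teichm\"uller space, biholomorphic automorphism, Kobayashi metric, BMO, VMO, strongly symmetric homeomorphism, chord-arc curve, Weil--Petersson class}

\begin{abstract}
We classify the biholomorphic maps between Teichm\"uller spaces that are defined by regularity conditions and carry their own complex structures. Under one hypothesis, which says that the space is stable under a dense family of asymptotically conformal deformations, every such map is a change of marking. This determines the automorphism groups of the BMO, VMO, and Weil--Petersson Teichm\"uller spaces and of the Teichm\"uller spaces of circle diffeomorphisms. For the VMO Teichm\"uller space on the real line, the automorphisms are exactly the strongly symmetric homeomorphisms that are uniformly continuous together with their inverses. The theorem also applies to the space of chord-arc curves, whose Kobayashi metric we show is not comparable to the Teichm\"uller metric. It follows that this space is not homogeneous.
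\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

Many classes of circle homeomorphisms have a Teichm\"uller space of their own. Such a space is a subset of the universal Teichm\"uller space $T=\Mob(\mathbb S)\backslash{\rm QS}(\mathbb S)$, and the Bers embedding realizes it as an open set in a function space with a finer topology. Examples are the BMO Teichm\"uller space $T_b$ and the space $T_c$ of chord-arc curves in Astala and Zinsmeister \cite{AZ}, the VMO Teichm\"uller spaces $T_v$ and $T_v(\mathbb R)$ in Shen and Wei \cite{SW} and Shen \cite{Sh}, the Weil--Petersson Teichm\"uller space in Cui \cite{Cu} and Takhtajan and Teo \cite{TT}, and the spaces of diffeomorphisms in Kirillov \cite{Ki} and Matsuzaki \cite{Mat}.

A basic problem on any of these complex manifolds is to find its automorphisms. For the Teichm\"uller space of a non-exceptional Riemann surface, every automorphism is a change of marking. This is due to Royden \cite{Ro} and Earle and Kra \cite{EK} in finite dimensions, to Earle and Gardiner \cite{EG} for $T$ and for bordered surfaces of finite topological type, to Lakic \cite{La1} for finite genus, and to Markovic \cite{Mar} in general. These theorems do not apply to the above spaces, which contain no open subset of $T$. For them, the known results construct automorphisms as right translations
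$$
R_h([f])=[f\circ h^{-1}].
$$
In particular, Wei and Matsuzaki \cite{WM1} introduced the group ${\rm SS}_{\rm uc}(\mathbb R)$ of all strongly symmetric homeomorphisms $h$ of $\mathbb R$ with $h$ and $h^{-1}$ uniformly continuous, and embedded it into the group $\Aut(T_v(\mathbb R))$ of biholomorphic automorphisms.

In this paper, we prove that there are no automorphisms other than right translations. One theorem covers all these spaces, and it holds over an arbitrary Riemann surface $\Sigma$ with $\dim T(\Sigma)=\infty$. We regard $T(\Sigma)$ as a domain in the Banach space $B(\Sigma)$ of bounded holomorphic quadratic differentials, and write $B_0(\Sigma)$ for the subspace of those vanishing at infinity.

\begin{definition}
Let $E$ be a complex Fr\'echet space continuously included in $B(\Sigma)$. A non-empty open subset $X$ of $E$ is {\it saturated in $T(\Sigma)$} if there is a complex linear subspace $E_0\subset E\cap B_0(\Sigma)$, dense in $B_0(\Sigma)$, such that
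$$
(X+E_0)\cap T(\Sigma)=X.
$$
We give $X$ the topology and the complex structure of $E$.
\end{definition}

For example, $T(\Sigma)\cap E$ is saturated whenever $E$ contains a dense subspace of $B_0(\Sigma)$. A biholomorphic map $T(\Sigma)\to T(\wt\Sigma)$ is called {\it geometric} if it is the change of marking by a quasiconformal homeomorphism $\Sigma\to\wt\Sigma$. The geometric automorphisms of $T$ are the maps $R_h$ with $h\in{\rm QS}(\mathbb S)$.

\begin{theorem}\label{main}
Let $X$ and $\wt X$ be saturated in infinite-dimensional Teichm\"uller spaces $T(\Sigma)$ and $T(\wt\Sigma)$. Then every biholomorphic map of a component of $X$ onto a component of $\wt X$ is the restriction of a unique geometric isomorphism $T(\Sigma)\to T(\wt\Sigma)$.
\end{theorem}

The case of the full Teichm\"uller spaces is Markovic's theorem, whose linear part (Proposition \ref{markovic}) we use. Our first application shows that the complex structure of a Teichm\"uller space determines the regularity class that defines it.

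\begin{theorem}\label{groups}
Let $\mathcal G$ be the strongly quasisymmetric group ${\rm SQS}(\mathbb S)$, the strongly symmetric group ${\rm SS}(\mathbb S)$, the Weil--Petersson class, ${\rm Diff}_+^{1+\alpha}(\mathbb S)$ with $0<\alpha<1$, or ${\rm Diff}_+^\infty(\mathbb S)$. Then $h\mapsto R_h$ is an isomorphism
$$
\mathcal G\cong\Aut(\Mob(\mathbb S)\backslash\mathcal G).
$$
No two of these Teichm\"uller spaces are biholomorphic, and none is biholomorphic to $T$.
\end{theorem}

On the real line, the uniform continuity assumed in \cite{WM1} turns out to be the exact condition.

\begin{theorem}\label{line}
The map $h\mapsto R_h$ is an isomorphism ${\rm SS}_{\rm uc}(\mathbb R)\cong\Aut(T_v(\mathbb R))$. In particular, the complex manifold $T_v(\mathbb R)$ is not homogeneous.
\end{theorem}

The classical proofs start from the equality of the Kobayashi and Teichm\"uller metrics. This equality is also known for various spaces of asymptotically conformal classes (see \cite{EGL2,Ya,FH}), but $T_b$, $T_v(\mathbb R)$, and $T_c$ are not of this kind, and for $T_c$ the equality fails. In what follows, the Kobayashi metric always means its infinitesimal form. Let $T_c^\circ$ be the component of $T_c$ containing the origin. We do not need to know whether $T_c$ is connected.

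\begin{theorem}\label{chordarc}
$(1)$ The Kobayashi metric of $T_b$ equals the Teichm\"uller norm. The ratio of the Kobayashi metric of $T_c$ to the Teichm\"uller norm is unbounded on the tangent space at the origin.
$(2)$ Every biholomorphic map between components of $T_c$ is the restriction of $R_h$ for some $h\in{\rm SQS}(\mathbb S)$.
$(3)$ The group $\Aut(T_c^\circ)$ contains ${\rm SS}(\mathbb S)$ properly, but it is not transitive on $T_c^\circ$. Hence $T_c$ is not homogeneous and is not biholomorphic to $T_b$.
\end{theorem}

The main point in the proof of Theorem \ref{main} is therefore to recover the Teichm\"uller norm from a Kobayashi metric that we cannot compute. We show that the Kobayashi metric is the maximum of the Teichm\"uller norm and an unknown function on $E/E_0$. We then prove that a linear isomorphism preserving such a maximum must preserve the Teichm\"uller norm.

The paper is arranged as follows.
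(Section 2): We state the results that we quote and prove some lemmas on quadratic differentials.
(Section 3): The Kobayashi metric of a saturated set is studied, and the derivative of a biholomorphic map is determined.
(Section 4): This information is integrated to prove Theorem \ref{main}.
(Section 5): Theorems \ref{groups} and \ref{line} are proved.
(Section 6): We compare $T_c$ with $T_b$ and prove Theorem \ref{chordarc}.

\section{Preliminaries}

\subsection{The Bers embedding and geometric isomorphisms}
We refer to \cite{GL} for the standard theory. Let $\Sigma=\mathbb D/\Gamma$ be a Riemann surface with $\dim T(\Sigma)=\infty$. The space $B(\Sigma)$ consists of the $\Gamma$-invariant holomorphic quadratic differentials $v$ on the exterior disk $\mathbb D^*$ with
$$
\Vert v\Vert_B=\sup\,(|\zeta|^2-1)^2|v(\zeta)|<\infty,
$$
and $T(\Sigma)$ lies in its ball of radius $6$.

For $x\in T(\Sigma)$, let $w_x(\zeta)=\zeta+O(1/\zeta)$ be the conformal map of $\mathbb D^*$ with Schwarzian derivative $x$. The quasicircle $w_x(\mathbb S)$ bounds a domain $\Omega_x\subset\{|z|<2\}$, on which the M\"obius group $\Gamma_x=w_x\Gamma w_x^{-1}$ acts. We set $\Sigma_x=\Omega_x/\Gamma_x$ and identify differentials on $\Sigma_x$ with their lifts to $\Omega_x$.

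Let $L^\infty(\Sigma_x)$ be the space of bounded Beltrami differentials and $M(\Sigma_x)$ its open unit ball. For $\nu\in M(\Sigma_x)$, take a quasiconformal map $W$ of the sphere with complex dilatation $\nu$ on $\Omega_x$ and $0$ elsewhere, and let $\Phi_x(\nu)$ be the Schwarzian derivative of $W\circ w_x$. The map $\Phi_x:M(\Sigma_x)\to T(\Sigma)$ is a holomorphic surjection with $\Phi_x(0)=x$. Its derivative at $0$ sends $\nu$ to
\begin{equation}\label{bers}
[\nu]_x(\zeta)=-\frac6\pi\,w_x'(\zeta)^2\iint_{\Omega_x}\frac{\nu(z)}{(z-w_x(\zeta))^4}\,dA(z).
\end{equation}
Let $Q_x$ be the Banach space of integrable holomorphic quadratic differentials on $\Sigma_x$. The pairing $\langle[\nu]_x,\varphi\rangle=\iint_{\Sigma_x}\nu\varphi$ identifies $B(\Sigma)$ with the dual of $Q_x$. The dual norm is the {\it Teichm\"uller norm}
$$
\Vert v\Vert_x=\min\{\Vert\nu\Vert_\infty:[\nu]_x=v\}.
$$

We write $\Delta$ for the unit disk of parameters. The lifting theorem of Earle, Kra and Krushkal \cite{EKK}, combined with the Schwarz lemma, reads as follows.

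\begin{proposition}\label{lift}
If $\gamma:\Delta\to T(\Sigma)$ is holomorphic and $\gamma(0)=x$, then $\gamma(t)=\Phi_x(t\nu_t)$ for a holomorphic map $t\mapsto\nu_t\in L^\infty(\Sigma_x)$ with $\Vert\nu_t\Vert_\infty\le1$. In particular, $\Vert\gamma'(0)\Vert_x\le1$.
\end{proposition}

The Cauchy estimate for $\Phi_x$ and this proposition applied to affine disks give
\begin{equation}\label{norms}
\frac{\Vert v\Vert_B}{6}\le\Vert v\Vert_x\le\frac{\Vert v\Vert_B}{{\rm dist}(x,\partial T(\Sigma))}.
\end{equation}

The geometric isomorphism induced by a quasiconformal map $\Sigma\to\wt\Sigma$ depends only on the boundary values on $\mathbb S$ of a lift of that map. Let $x\in T(\Sigma)$ and $y\in T(\wt\Sigma)$, and let $g:\Sigma_x\to\wt\Sigma_y$ be a conformal isomorphism with a lift $G:\Omega_x\to\Omega_y$. Then
\begin{equation}\label{boundary}
w_y^{-1}\circ G\circ w_x|_{\mathbb S}
\end{equation}
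is such a boundary map. We denote the resulting geometric isomorphism by $H_g$. It satisfies $H_g\circ\Phi_x=\Phi_y\circ g_*$, so that
\begin{equation}\label{dH}
H_g(x)=y,\qquad\langle d_xH_g(v),\psi\rangle=\langle v,g^*\psi\rangle\quad(\psi\in Q_y).
\end{equation}
Every geometric isomorphism sending $x$ to $y$ has this form. The next result is due to Markovic \cite{Mar}; for the disk, see also \cite{EG}.

\begin{proposition}\label{markovic}
Every surjective complex linear isometry $Q_y\to Q_x$ has the form $\psi\mapsto\theta g^*\psi$, where $g:\Sigma_x\to\wt\Sigma_y$ is a conformal isomorphism and $\theta$ is a constant with $|\theta|=1$.
\end{proposition}

\subsection{Differentials vanishing at infinity}
The closed subspace $B_0(\Sigma)$ consists of all $v$ for which $(|\zeta|^2-1)^2|v(\zeta)|$ vanishes at infinity as a function on $\mathbb D^*/\Gamma$. Similarly, $L_0^\infty(\Sigma_x)$ is the closure in $L^\infty(\Sigma_x)$ of the compactly supported differentials. Earle, Gardiner and Lakic \cite{EGL1} and Earle, Markovic and \v Sari\'c \cite{EMS} proved the following, which says that the asymptotic Bers map is well defined and injective.

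\begin{proposition}\label{asymptotic}
Two points $x_1,x_2\in T(\Sigma)$ satisfy $x_2-x_1\in B_0(\Sigma)$ if and only if $x_2=\Phi_{x_1}(\nu)$ for some $\nu\in M(\Sigma_{x_1})\cap L_0^\infty(\Sigma_{x_1})$.
\end{proposition}

\begin{corollary}\label{little}
$(1)$ If $\nu_1,\nu_2\in M(\Sigma_x)$ and $\nu_1-\nu_2\in L_0^\infty(\Sigma_x)$, then $\Phi_x(\nu_1)-\Phi_x(\nu_2)\in B_0(\Sigma)$.
$(2)$ The map $\nu\mapsto[\nu]_x$ is an open surjection of $L_0^\infty(\Sigma_x)$ onto $B_0(\Sigma)$.
\end{corollary}

\begin{proof}
The chain rule for complex dilatations gives (1). Differentiating (1), we see that the map in (2) takes values in $B_0(\Sigma)$. It is onto for $x=0$, because the harmonic Beltrami differential of an element of $B_0(\Sigma)$ vanishes at infinity. For general $x$, Proposition \ref{asymptotic} shows that the change of base point $T(\Sigma_x)\to T(\Sigma)$ carries $T(\Sigma_x)\cap B_0(\Sigma_x)$ onto $T(\Sigma)\cap(x+B_0(\Sigma))$. Its derivative thus carries $B_0(\Sigma_x)$ onto $B_0(\Sigma)$, which reduces surjectivity to the previous case. The open mapping theorem completes the proof.
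\end{proof}

The next two lemmas are variants of known facts about Strebel's frame mapping condition (see \cite{EG,GL,La2}). We include proofs of the forms that we need. Let $\Vert v\Vert_{x,e}$ be the distance from $v$ to $B_0(\Sigma)$ in the norm $\Vert\cdot\Vert_x$. The closed unit ball of $Q_x$ is compact for locally uniform convergence. If $\varphi_n\to\varphi$ locally uniformly in this ball, then
\begin{equation}\label{split}
\Vert\varphi_n\Vert=\Vert\varphi\Vert+\Vert\varphi_n-\varphi\Vert+o(1),\qquad
\langle v,\varphi_n\rangle\to\langle v,\varphi\rangle\quad(v\in B_0(\Sigma)).
\end{equation}
The first relation follows from dominated convergence, and the second from Corollary \ref{little} (2).

\begin{lemma}\label{strebel}
If $\Vert v\Vert_x>\Vert v\Vert_{x,e}$, then there is a unique unit vector $\varphi_v\in Q_x$ with $\langle v,\varphi_v\rangle=\Vert v\Vert_x$. The only $a\in B(\Sigma)$ with $\Vert a\Vert_x\le1$ and $\re\langle a,\varphi_v\rangle\ge1$ is $v/\Vert v\Vert_x$. Moreover, for every $u\in B(\Sigma)$ and real $s$,
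$$
\frac{d}{ds}\Big|_{s=0}\Vert v+su\Vert_x=\re\langle u,\varphi_v\rangle.
$$
\end{lemma}

\begin{proof}
Take unit vectors with $\re\langle v,\varphi_n\rangle\to\Vert v\Vert_x$, and let $\varphi$ be a locally uniform limit of a subsequence. By \eqref{split},
$$
\Vert v\Vert_x\le\Vert v\Vert_x\Vert\varphi\Vert+\Vert v\Vert_{x,e}(1-\Vert\varphi\Vert).
$$
Hence $\Vert\varphi\Vert=1$, the subsequence converges in norm, and $\langle v,\varphi\rangle=\Vert v\Vert_x$. The conditions $\Vert\nu\Vert_\infty\le1$ and $\re\iint\nu\varphi\ge1$ force $\nu=|\varphi|/\varphi$, and this quotient determines the unit vector $\varphi$. This proves both uniqueness assertions, and shows that every maximizing sequence converges to $\varphi_v$. In particular, $\varphi_{v+su}\to\varphi_v$ as $s\to0$. The last assertion now follows from
$$
s\,\re\langle u,\varphi_v\rangle\le\Vert v+su\Vert_x-\Vert v\Vert_x\le s\,\re\langle u,\varphi_{v+su}\rangle.
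$$
\end{proof}

\begin{lemma}\label{dual}
$(1)$ The dual of $(B_0(\Sigma),\Vert\cdot\Vert_x)$ is isometrically $Q_x$.
$(2)$ If $[\lambda]_x\in B_0(\Sigma)$ and $\varepsilon>0$, then there is a compactly supported measurable function $0\le\chi\le1$ on $\Sigma_x$ with $\Vert[(1-\chi)\lambda]_x\Vert_x<\varepsilon$.
$(3)$ If $E_0$ is a dense subspace of $B_0(\Sigma)$, then the convex hull of $\{\varphi_v:v\in E_0\setminus\{0\}\}$ is norm dense in the closed unit ball of $Q_x$.
\end{lemma}

\begin{proof}
The natural map $Q_x\to B_0(\Sigma)^*$ is injective. By \eqref{split}, the image of the closed unit ball is weak$^*$ compact. This image is convex and computes the norm of $B_0(\Sigma)$, so it is the whole dual ball by the Hahn--Banach theorem. This proves (1). It also shows that weak$^*$ convergence in the ball is locally uniform convergence.

Let $\chi_n$ be the characteristic functions of a compact exhaustion. The vectors $[(1-\chi_n)\lambda]_x$ belong to $B_0(\Sigma)$ and tend weakly to $0$ by (1). Mazur's theorem on convex combinations gives (2).

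The convex hull in (3) computes the norm of $B_0(\Sigma)$, so it is weak$^*$ dense in the ball. By \eqref{split}, its norm closure contains every unit vector, and hence the ball.
\end{proof}

\subsection{Point evaluations}
For $z\in\Omega_x$, define $K_x(z)\in B(\Sigma)$ by
$$
\langle K_x(z),\varphi\rangle=\varphi(z)\quad(\varphi\in Q_x).
$$
By the mean value property, $K_x(z)$ has a compactly supported representative, so it lies in $B_0(\Sigma)$. We shall show that these vectors distinguish the points of $\Sigma_x$. We first recall a classical fact.

\begin{lemma}\label{field}
If $[\nu]_x=0$, then $\nu=\bar\partial V$ for a continuous vector field $V$ on $\Sigma_x$ of bounded hyperbolic length.
\end{lemma}

\begin{proof}
Uniformize $\Sigma_x$ by $\mathbb D$. By taking Poincar\'e series, we see that the lift of $\nu$ annihilates all integrable holomorphic functions on $\mathbb D$. Its Cauchy transform $V$ therefore vanishes off $\mathbb D$. This is the only continuous solution of $\bar\partial V=\nu$ on $\overline{\mathbb D}$ that vanishes on $\mathbb S$. Hence the assignment $\nu\mapsto V$ commutes with the M\"obius transformations of $\mathbb D$. It follows that $V$ descends to $\Sigma_x$, and that the bound $|V(0)|\le2\Vert\nu\Vert_\infty$ implies $|V(z)|\le2\Vert\nu\Vert_\infty(1-|z|^2)$.
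\end{proof}

\begin{lemma}\label{separate}
If $z_1,z_2\in\Omega_x$ lie over distinct points $q_1,q_2\in\Sigma_x$, then $K_x(z_1)$ and $K_x(z_2)$ are linearly independent.
\end{lemma}

\begin{proof}
Suppose that $c_1\varphi(z_1)+c_2\varphi(z_2)=0$ for all $\varphi\in Q_x$, where $(c_1,c_2)\ne(0,0)$. Take a compactly supported vector field $V_0$, smooth off $q_1$ and $q_2$, that equals $c_j(z-z_j)^{-1}\partial/\partial z$ near $q_j$. Let $\nu=\bar\partial V_0$ off these points. By the Stokes theorem, $\iint\nu\varphi=-\pi\sum c_j\varphi(z_j)=0$ for all $\varphi\in Q_x$. Subtracting the field of Lemma \ref{field} from $V_0$, we obtain a meromorphic vector field $V\not\equiv0$. It has at most simple poles at $q_1,q_2$, no other poles, and bounded hyperbolic length outside a compact set.

If $\varphi\in Q_x$ vanishes to order two at $q_1$ and $q_2$, then $V^2\varphi$ is a holomorphic function that is integrable for the hyperbolic area. Thus $|V^2\varphi|^{1/2}$ is a non-negative subharmonic $L^2$ function on a complete surface. Such a function is constant by a theorem of Yau \cite{Yau}. Hence $\varphi$ is a constant multiple of $V^{-2}$. This gives $\dim Q_x\le5$, a contradiction.
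\end{proof}

By \eqref{dH}, we have
\begin{equation}\label{K}
d_xH_g(K_x(z))=G'(z)^2K_y(G(z)).
\end{equation}
Lemma \ref{separate} therefore implies the following.

\begin{corollary}\label{unique}
Let $g_1,g_2:\Sigma_x\to\wt\Sigma_y$ be conformal isomorphisms. If $d_xH_{g_1}$ is a constant multiple of $d_xH_{g_2}$ on a dense subspace of $B_0(\Sigma)$, then $g_1=g_2$.
\end{corollary}

\section{The Kobayashi metric of a saturated set}

Let $X\subset E$ be saturated in $T(\Sigma)$ with respect to $E_0$. For $x\in X$ and $v\in E$, the {\it Kobayashi metric} $k_x(v)$ is the infimum of all $c>0$ for which there is a holomorphic map $\gamma:\Delta\to X$ with $\gamma(0)=x$ and $\gamma'(0)=v/c$. We put
$$
p_x(v)=\inf_{u\in E_0}k_x(v+u).
$$
Both functions are positively homogeneous, and $p_x$ is invariant under translation by $E_0$. Proposition \ref{lift} gives $k_x(v)\ge\Vert v\Vert_x$, and hence $p_x(v)\ge\Vert v\Vert_{x,e}$.

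If $\gamma$ is as above, $u\in E$, and $0<r<1$, then $t\mapsto\gamma(rt)+rstu/c$ maps $\Delta$ into $X$ for all small $s$, because $X$ is open. Thus $k_x$ is upper semicontinuous along lines, and so is $p_x$:
\begin{equation}\label{usc}
\limsup_{s\to0}p_x(v+su)\le p_x(v).
\end{equation}

\begin{proposition}\label{formula}
For all $x\in X$ and $v\in E$, we have $k_x(v)=\max\{\Vert v\Vert_x,\,p_x(v)\}$.
\end{proposition}

\begin{proof}
The inequality $\ge$ has been seen. For the converse, suppose that $\Vert v\Vert_x<c$ and $k_x(v+u)<c$, where $c<1$ and $u\in E_0$. By homogeneity, it suffices to prove $k_x(v)\le1$.

Take a disk $\gamma_0$ in $X$ with $\gamma_0(0)=x$ and $\gamma_0'(0)=(v+u)/c$, and set $\gamma(t)=\gamma_0(ct)$. By Proposition \ref{lift},
$$
\gamma(t)=\Phi_x(t\nu_t),\qquad\Vert\nu_t\Vert_\infty\le c,\qquad[\nu_0]_x=v+u.
$$
Write $v=[\mu]_x$ with $\Vert\mu\Vert_\infty\le c$, and put $\lambda=\nu_0-\mu$. Then $[\lambda]_x=u\in B_0(\Sigma)$. By Lemma \ref{dual} (2) and Corollary \ref{little} (2), there are a compactly supported function $0\le\chi\le1$ and $\eta\in L_0^\infty(\Sigma_x)$ such that
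$$
[\eta]_x=[(1-\chi)\lambda]_x,\qquad\Vert\eta\Vert_\infty<1-c.
$$
We define
$$
\sigma_t=\chi\mu+(1-\chi)\nu_t-\eta,\qquad\gamma_1(t)=\Phi_x(t\sigma_t).
$$
Then $\Vert\sigma_t\Vert_\infty<1$ and $[\sigma_0]_x=v$. Thus $\gamma_1$ is a holomorphic disk in $T(\Sigma)$ with $\gamma_1(0)=x$ and $\gamma_1'(0)=v$. Since $\sigma_t-\nu_t$ vanishes at infinity, Corollary \ref{little} (1) shows that $\gamma_1-\gamma$ is a holomorphic map into $B_0(\Sigma)$. Its Taylor series begins with $-tu$.

Fix $r<1$. The compact set $\gamma_1(r\overline\Delta)$ has positive distance from $\partial T(\Sigma)$. We truncate the Taylor series of $\gamma_1-\gamma$ and approximate its coefficients of degree at least two by elements of $E_0$. This produces a polynomial $P(t)=-tu+O(t^2)$ with coefficients in $E_0$ such that $\gamma+P$ maps $r\Delta$ into $T(\Sigma)$. The map $\gamma+P$ is holomorphic into $E$, and it takes values in $X$ because $X$ is saturated. Its derivative at $0$ is $v$. Hence $k_x(v)\le1/r$, and we let $r\to1$.
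\end{proof}

We can now determine the linear maps that preserve the Kobayashi metric. The argument is related to the adjointness theorem in \cite{EG} and to the theory of $M$-ideals \cite{HWW}. Here, however, $k_x$ is not known to be convex, and the map is not assumed to be bounded for the Teichm\"uller norms. Let $\wt X\subset\wt E$ be saturated in $T(\wt\Sigma)$ with respect to $\wt E_0$.

\begin{proposition}\label{linear}
Let $x\in X$ and $y\in\wt X$. Suppose that $L:E\to\wt E$ is a complex linear bijection with $k_y(Lv)=k_x(v)$ for all $v\in E$. Then $L=\theta\,d_xH_g|_E$ for a conformal isomorphism $g:\Sigma_x\to\wt\Sigma_y$ and a constant $\theta$ with $|\theta|=1$.
\end{proposition}

\begin{proof}
Let $v\in E_0$ with $\Vert v\Vert_x=1$. Then $p_x(v)=0$, so $k_y(Lv)=k_x(v)=1$ by Proposition \ref{formula}. The main step is to prove
\begin{equation}\label{strict}
p_y(Lv)<1.
\end{equation}

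Suppose that $p_y(Lv)=1$. Write $Lv=[\nu]_y$ with $\Vert\nu\Vert_\infty\le1$. By Corollary \ref{little} (2), we can fix a non-zero vector $b=[\omega]_y\in\wt E_0$ with $\omega\in L_0^\infty(\wt\Sigma_y)$ and $\Vert\omega\Vert_\infty\le1$. Let $\chi_n$ be the characteristic function of a compact set outside which $|\omega|\le1/n$. Then
$$
\Vert(1-\chi_n)\nu\pm\omega\Vert_\infty\le1+1/n.
$$
Choose $u_n\in\wt E_0$ with $\Vert u_n+[\chi_n\nu]_y\Vert_y\le1/n$, and define $a_n^\pm\in E$ by
$$
La_n^\pm=Lv+u_n\pm b.
$$
We have $\Vert La_n^\pm\Vert_y\le1+2/n$ and $p_y(La_n^\pm)=1$. Proposition \ref{formula} yields
\begin{equation}\label{an}
\max\{\Vert a_n^\pm\Vert_x,\,p_x(a_n^\pm)\}=k_y(La_n^\pm)\le1+2/n.
\end{equation}

Consider $v_s=(1-s)v+sa_n^\pm$ for $0<s<1/3$. Since $Lv_s\in Lv+\wt E_0$, we have $k_x(v_s)=k_y(Lv_s)\ge p_y(Lv)=1$. Since $v\in E_0$, we also have $p_x(v_s)=s\,p_x(a_n^\pm)<1$. Hence $\Vert v_s\Vert_x\ge1=\Vert v\Vert_x$. Letting $s\to0$ and using Lemma \ref{strebel}, we obtain
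$$
\re\langle a_n^\pm,\varphi_v\rangle\ge1.
$$
By this inequality, \eqref{an}, and Lemma \ref{strebel}, the only weak$^*$ cluster point in $Q_x^*$ of the bounded sequences $a_n^+$ and $a_n^-$ is $v$. Thus $a_n^+-a_n^-\to0$ in the weak$^*$ topology. But this difference is the fixed non-zero vector $2L^{-1}b$. This contradiction proves \eqref{strict}.

It follows that $\Vert Lv\Vert_y=1>p_y(Lv)\ge\Vert Lv\Vert_{y,e}$, so Lemma \ref{strebel} applies to $Lv$. Let $u\in E$ be arbitrary. By \eqref{usc} and Proposition \ref{formula}, for all small real $s$,
$$
\Vert v+su\Vert_x=k_x(v+su)=k_y(Lv+sLu)=\Vert Lv+sLu\Vert_y.
$$
We differentiate at $s=0$, for $u$ and for $iu$, and obtain
\begin{equation}\label{pair}
\langle u,\varphi_v\rangle=\langle Lu,\varphi_{Lv}\rangle\qquad(u\in E).
\end{equation}
Taking the supremum over $v$ and using Lemma \ref{dual} (3), we get $\Vert u\Vert_x\le\Vert Lu\Vert_y$. The same argument applies to $L^{-1}$. Therefore $L$ preserves the Teichm\"uller norms.

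The adjoint $L^*$ is now an isometry of the dual of $(\wt E,\Vert\cdot\Vert_y)$ onto the dual of $(E,\Vert\cdot\Vert_x)$. By Lemma \ref{dual} (1), these duals contain $Q_y$ and $Q_x$ isometrically. By \eqref{pair} and Lemma \ref{dual} (3), $(L^*)^{-1}$ maps $Q_x$ into $Q_y$. By symmetry, $L^*$ maps $Q_y$ onto $Q_x$. Proposition \ref{markovic} and \eqref{dH} complete the proof.
\end{proof}

\section{Families of conformal maps: Proof of Theorem \ref{main}}

Proposition \ref{linear} attaches a geometric isomorphism to each point of $X$. We must show that it does not depend on the point, although the group of geometric automorphisms need not be discrete. We do this by proving that the conformal maps $G$ vary holomorphically.

Let $t\mapsto x_t$ be a holomorphic disk in $T(\Sigma)$. By Proposition \ref{lift}, the maps $w_{x_t}$ extend to quasiconformal homeomorphisms of $\mathbb C$ that conjugate $\Gamma$ to $\Gamma_{x_t}$, are holomorphic in $t$, and are jointly continuous. We keep the same notation for the extensions. In particular,
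$$
\mathcal V=\{(t,z):t\in\Delta,\ z\in\Omega_{x_t}\}
$$
is open in $\mathbb C^2$.

\begin{lemma}\label{holomorphic}
The map $(t,z)\mapsto K_{x_t}(z)$ is holomorphic from $\mathcal V$ to $B_0(\Sigma)$.
\end{lemma}

\begin{proof}
Locally on $\mathcal V$, there is $r>0$ such that the disk of radius $r$ about $z$ lies in $\Omega_{x_t}$ and projects injectively to $\Sigma_{x_t}$. Then $\Vert K_{x_t}(z)\Vert_{x_t}\le1/(\pi r^2)$, so the map is locally bounded by \eqref{norms}. It thus suffices to prove that its value at each finite $\zeta\in\mathbb D^*$ is holomorphic. Unfolding the integral in \eqref{bers} gives
$$
K_{x_t}(z)(\zeta)=-\frac6\pi\,w_{x_t}'(\zeta)^2\sum_{\tau\in\Gamma}\frac{\tau_t'(z)^2}{(\tau_t(z)-w_{x_t}(\zeta))^4},\qquad\tau_t=w_{x_t}\circ\tau\circ w_{x_t}^{-1}.
$$
Each term is holomorphic in $(t,z)$. By the mean value inequality, the sum of the absolute values of the terms is at most
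$$
\frac1{\pi r^2}\iint_{\Omega_{x_t}}|\xi-w_{x_t}(\zeta)|^{-4}\,dA(\xi),
$$
which is locally bounded in $t$. Vitali's theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F$ be the given map, defined on a component $U$ of $X$. Its derivative preserves the Kobayashi metric. By Proposition \ref{linear} and Corollary \ref{unique}, for each $x\in U$ there is a unique geometric isomorphism $H^x$ such that $H^x(x)=F(x)$ and $d_xF$ is a constant multiple of $d_xH^x$ on $E_0$. The constant has modulus one. We show that $H^x$ is constant on every affine disk $x_t=x_0+tu$ $(t\in\Delta)$ in $U$. Then $H^x$ is locally constant, hence constant on $U$, and the theorem follows.

Set $y_t=F(x_t)$, and define $\wt{\mathcal V}$ for this disk as above. Write $H^{x_t}=H_{g_t}$ and $d_{x_t}F=\theta_t\,d_{x_t}H_{g_t}|_E$. Choose a lift $G_t:\Omega_{x_t}\to\Omega_{y_t}$ of each $g_t$; at this stage we know no regularity in $t$. Let
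$$
A_t=\theta_t\,d_{x_t}H_{g_t}|_{B_0(\Sigma)}.
$$
These operators preserve the Teichm\"uller norms, so they are locally uniformly bounded by \eqref{norms}. For $v\in E_0$, the vector $A_tv=d_{x_t}F(v)$ is holomorphic in $t$. By density, $A_t$ is a holomorphic family of operators. Hence, by Lemma \ref{holomorphic} and \eqref{K},
\begin{equation}\label{Psi}
\Psi(t,z):=A_tK_{x_t}(z)=\theta_tG_t'(z)^2K_{y_t}(G_t(z))
\end{equation}
is holomorphic on $\mathcal V$.

We first make $G_t(z)$ holomorphic on a small bidisk. Fix $t$. By Lemma \ref{separate}, the values of $K_{y_t}$ do not lie in one line. Thus there are rational points $\zeta_1,\zeta_2\in\mathbb D^*$ such that, with
$$
m(s,z)=\frac{\Psi(s,z)(\zeta_1)}{\Psi(s,z)(\zeta_2)},\qquad
\wt m(s,\xi)=\frac{K_{y_s}(\xi)(\zeta_1)}{K_{y_s}(\xi)(\zeta_2)},
$$
the function $\wt m(t,\cdot)$ is meromorphic and non-constant. Choose $z_0$ so that the denominator and the derivative of this function do not vanish at $G_t(z_0)$. By \eqref{Psi} and the implicit function theorem, there are disks $\Delta_1\ni t$, $D\ni z_0$, and $\wt D\supset G_t(D)$, with rational centers and radii, having the following properties: $\Delta_1\times D\subset\mathcal V$, $\Delta_1\times\wt D\subset\wt{\mathcal V}$, and for $(s,z)\in\Delta_1\times D$ the equation $\wt m(s,\xi)=m(s,z)$ has a unique solution $\xi=\Xi(s,z)$ in $\wt D$, which is holomorphic in $(s,z)$. Then $\Xi(t,\cdot)=G_t$ on $D$.

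There are only countably many choices of $(\zeta_1,\zeta_2,\Delta_1,D,\wt D)$, and each determines $\Xi$. We fix one that occurs for uncountably many $t$. For these $t$, the vectors $\Psi(t,z)$ and $K_{y_t}(\Xi(t,z))$ are linearly dependent. Linear dependence is expressed by the vanishing of $2\times2$ determinants that are holomorphic in $t$, so it holds for all $t\in\Delta_1$ and $z\in D$. By \eqref{Psi} and Lemma \ref{separate}, $\Xi(t,z)$ and $G_t(z)$ lie over the same point of $\wt\Sigma_{y_t}$. After composing each $G_t$ with a covering transformation, we may therefore assume that $G_t(z)=\Xi(t,z)$ on $\Delta_1\times D$.

Next, we claim that $G_t(z)$ is holomorphic on all of $\mathcal V\cap(\Delta_1\times\mathbb C)$. Suppose that it is holomorphic near $(t_0,z_1)$, and that the closed disk of radius $r$ about $z_1$ lies in $\Omega_{x_{t_0}}$. On a neighborhood of $t_0$, the Taylor coefficients $c_n(t)$ of $G_t$ at $z_1$ are holomorphic, and $|c_n(t)|\le2r^{-n}$ because $|G_t|\le2$. Hence $G_t(z)$ is holomorphic near $(t_0,z)$ whenever $|z-z_1|<r$. Since $\Omega_{x_{t_0}}$ is connected, the claim follows.

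We now pass to the boundary. Let $h_t=w_{y_t}^{-1}\circ G_t\circ w_{x_t}|_{\mathbb S}$, and fix $t_0\in\Delta_1$ and $\xi\in\mathbb S$. For $0<r<1$, the function
$$
f_r(t)=G_t(w_{x_t}(r\xi))-w_{y_t}(h_{t_0}(\xi))
$$
is holomorphic on $\Delta_1$ and bounded by $4$. It has no zeros, because the first term lies in $\Omega_{y_t}$ and the second on $\partial\Omega_{y_t}$. As $r\to1$, it converges pointwise, hence locally uniformly, to
$$
w_{y_t}(h_t(\xi))-w_{y_t}(h_{t_0}(\xi)).
$$
This limit vanishes at $t_0$, so it vanishes identically by Hurwitz's theorem. Thus $h_t=h_{t_0}$. By \eqref{boundary}, $H^{x_t}$ is one geometric isomorphism $H$ for all $t\in\Delta_1$.

Finally, the identity theorem shows, for every $t\in\Delta$, that $F(x_t)=H(x_t)$ and that $d_{x_t}F(v)$ and $d_{x_t}H(v)$ are linearly dependent for all $v\in E_0$. Every non-zero vector of $E_0$ is then an eigenvector of $(d_{x_t}H)^{-1}d_{x_t}F$, so this map is a scalar on $E_0$. The uniqueness of $H^{x_t}$ gives $H^{x_t}=H$ for all $t\in\Delta$.
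\end{proof}

\section{Automorphism groups: Proofs of Theorems \ref{groups} and \ref{line}}

From now on, $\Sigma=\mathbb D$. A point $x\in T$ corresponds to the class of the welding homeomorphism $\beta^{-1}\circ w_x|_{\mathbb S}$, where $\beta:\mathbb D\to\Omega_x$ is a Riemann map. The map $H_g$ is then $R_h$ for the homeomorphism $h$ in \eqref{boundary}. By Corollary \ref{unique}, $h$ is determined by the restriction of $R_h$ to any component of a saturated set.

Recall that an orientation-preserving homeomorphism $h$ of $\mathbb S$ or $\mathbb R$ is {\it strongly quasisymmetric} if it is locally absolutely continuous and $|h'|$ is an $A_\infty$-weight. It is {\it strongly symmetric} if moreover $\log|h'|\in{\rm VMO}$.

We use the following known facts. For each group $\mathcal G$ in the table, $\Mob(\mathbb S)\backslash\mathcal G$ equals $T\cap E$ and carries the complex structure of $E$. It is connected, and $R_h$ is a biholomorphic automorphism of it for every $h\in\mathcal G$.

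\begin{center}
\small
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{l|l|l}
$\mathcal G$ & condition on $v\in B(\mathbb D)$ defining $E$ & references\\ \hline
${\rm SQS}(\mathbb S)$ & $|v|^2(|\zeta|^2-1)^3dA$ is Carleson & \cite{AZ,SW}\\
${\rm SS}(\mathbb S)$ & $|v|^2(|\zeta|^2-1)^3dA$ is vanishing Carleson & \cite{SW}\\
Weil--Petersson & $\iint|v|^2(|\zeta|^2-1)^2dA<\infty$ & \cite{Cu,TT}\\
${\rm Diff}_+^{1+\alpha}(\mathbb S)$ & $v(\zeta)=O((|\zeta|-1)^{\alpha-2})$ as $|\zeta|\to1$ & \cite{Mat}\\
${\rm Diff}_+^\infty(\mathbb S)$ & $v$ is smooth up to $\mathbb S$ & \cite{Ki,Le}
\end{tabular}
\end{center}

\begin{proof}[Proof of Theorem \ref{groups}]
Each $E$ contains the linear span $E_0$ of the functions $\zeta^{-n}$ $(n\ge4)$, which is dense in $B_0(\mathbb D)$. Hence each $T\cap E$ is saturated, as is $T$ itself. Let $\mathcal G_1$ and $\mathcal G_2$ be groups from the table or ${\rm QS}(\mathbb S)$. By Theorem \ref{main}, a biholomorphic map between their Teichm\"uller spaces is $R_h$ for a unique $h\in{\rm QS}(\mathbb S)$. Both groups contain $\Mob(\mathbb S)$, so $\mathcal G_1\circ h^{-1}=\mathcal G_2$. This implies $h\in\mathcal G_2$ and $\mathcal G_1=\mathcal G_2$.
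\end{proof}

We transfer $T$ to $\mathbb R\cup\{\infty\}$ by a Cayley transformation. By \cite{Sh} and \cite{WM3}, the space $T_v(\mathbb R)={\rm Aff}(\mathbb R)\backslash{\rm SS}(\mathbb R)$ is the domain $T\cap E$, where $E$ consists of all $v$ on the lower half-plane such that $|v|^2|{\rm Im}\,\zeta|^3dA$ is a vanishing Carleson measure. We also use the fact that every $f\in{\rm SS}(\mathbb R)$ is symmetric (see \cite[Section 3]{WM1}), which means that
$$
q_f(a,t)=\frac{f(a+t)-f(a)}{f(a)-f(a-t)}\to1\quad(t\to0)
$$
uniformly in $a\in\mathbb R$.

\begin{proof}[Proof of Theorem \ref{line}]
The group ${\rm SS}_{\rm uc}(\mathbb R)$ acts biholomorphically by \cite[Section 5]{WM1}. Conversely, the differentials $\zeta^{-n}d\zeta^2$ $(n\ge4)$ become $O(|\zeta-i|^{-4})$ on the lower half-plane, so they belong to $E$. Thus $T_v(\mathbb R)$ is saturated. By Theorem \ref{main}, every automorphism is $R_h$ for a unique quasisymmetric homeomorphism $h$ of $\mathbb R\cup\{\infty\}$. Let $\mathcal X$ be the set of all $m\circ f$ with $m\in{\rm PSL}(2,\mathbb R)$ and $f\in{\rm SS}(\mathbb R)$. Then $\mathcal X\circ h=\mathcal X$.

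We first show that $h(\infty)=\infty$. Otherwise, $a=h^{-1}(\infty)$ is finite. Every $f\in\mathcal X$ that is finite at $a$ satisfies $q_f(a,t)\to1$. Take a smooth increasing diffeomorphism $g$ of $\mathbb R$ with $g(s)=s$ for $s\le-1$ and $g(s)=2s$ for $s\ge1$. It belongs to ${\rm SS}(\mathbb R)$, since $\log g'$ is bounded and Lipschitz. Hence $-1/h$ and $-1/(g\circ h)$ both belong to $\mathcal X$, and both vanish at $a$. They coincide on one side of $a$ and differ by a factor $2$ on the other side. Their quotients $q(a,t)$ cannot both tend to $1$, which is a contradiction.

The elements of $\mathcal X$ fixing $\infty$ form ${\rm SS}(\mathbb R)$. Therefore $g\circ h\in{\rm SS}(\mathbb R)$ for every $g\in{\rm SS}(\mathbb R)$, and in particular $h\in{\rm SS}(\mathbb R)$. Suppose that $h$ is not uniformly continuous. Then there are $\ell>0$ and arbitrarily short intervals whose images have length at least $4\ell$. Passing to subintervals, we find $a_n\in\mathbb R$, $t_n\to0$, and $c_n\in2\ell\mathbb Z$ with $h(a_n\pm t_n)=c_n\pm\ell$. Since $h$ is symmetric, $h(a_n)-c_n\to0$. As in the example of \cite[Section 6]{WM1}, we test against a map with periodic derivative, namely
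$$
g(s)=s+\frac{\ell}{2\pi}\cos\frac{\pi s}{\ell}.
$$
This map belongs to ${\rm SS}(\mathbb R)$, but $q_{g\circ h}(a_n,t_n)\to(\pi-1)/(\pi+1)$. This contradicts $g\circ h\in{\rm SS}(\mathbb R)$. Hence $h$ is uniformly continuous. The same argument applies to $h^{-1}$, so $h\in{\rm SS}_{\rm uc}(\mathbb R)$.

The orbit of the origin thus consists of classes of uniformly continuous maps. The map $s\mapsto s(|s|+2)$ belongs to ${\rm SS}(\mathbb R)$ (see \cite[Section 6]{WM1}), and its class is not in this orbit.
\end{proof}

\section{Comparison of $T_c$ and $T_b$: Proof of Theorem \ref{chordarc}}

Let $\mathcal B$ and $\mathcal B_0$ be the first two spaces $E$ in the table, so that $T_b=T\cap\mathcal B$ and $T_v=T\cap\mathcal B_0$. The set $T_c$ consists of all $x\in T$ for which $\partial\Omega_x$ is a chord-arc curve. It is an open subset of $T_b$ (see \cite{AZ}). Write $T_c=\Mob(\mathbb S)\backslash{\rm CQS}$. Wei and Matsuzaki \cite[Proposition 3.1, Theorems 4.1 and 5.1]{WM2} proved that
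\begin{equation}\label{foliation}
{\rm CQS}^{-1}={\rm CQS},\qquad{\rm SS}(\mathbb S)\circ{\rm CQS}={\rm CQS},\qquad(T_c+\mathcal B_0)\cap T_b=T_c.
\end{equation}
Hence $T_c$ is saturated in $T$, with $E=\mathcal B$ and $E_0=\mathcal B_0$.

We need two further facts from \cite[Sections 5 and 6]{SW}. First, $\Phi_0$ is holomorphic into $T_b$ on the space of Beltrami coefficients $\nu$ for which $|\nu|^2(1-|z|)^{-1}dA$ is a Carleson measure. Second, $x\mapsto\log w_x'$ is continuous from $T_b$ to ${\rm BMOA}$.

\begin{proof}[Proof of Theorem \ref{chordarc} $(1)$]
For $T_b$, it suffices by homogeneity to consider the origin. Let $v\in\mathcal B$ with $\Vert v\Vert_0<c<1$. We show that $k_0(v)\le1$. Take a representative $\nu_0$ of $v$ with $\Vert\nu_0\Vert_\infty\le c$, and let $\nu_1$ be the harmonic representative. Then $|\nu_1|^2(1-|z|)^{-1}dA$ is a Carleson measure, and $|\nu_1|$ is Lipschitz for the hyperbolic distance $d_H$. Set
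$$
Y=\{z\in\mathbb D:|\nu_1(z)|\ge c\},\qquad\chi(z)=\max\{0,\,1-d_H(z,Y)/N\},
$$
with $\chi=0$ if $Y$ is empty. We have $|\nu_1|\ge c/2$ on hyperbolic disks of a fixed radius about the points of $Y$. Hence $\sum(1-|z_j|)\delta_{z_j}$ is a Carleson measure for a maximal $1$-separated subset $\{z_j\}$ of $Y$. So is the restriction of $(1-|z|)^{-1}dA$ to the support of $\chi$, which lies within distance $N+1$ of $\{z_j\}$.

By Lemma \ref{field}, $\nu_0-\nu_1=\bar\partial V$ with $V$ of bounded hyperbolic length. Put
$$
\nu=\nu_1+\bar\partial(\chi V)=\chi\nu_0+(1-\chi)\nu_1+V\bar\partial\chi.
$$
Since $\chi V$ vanishes on $\mathbb S$, the Stokes theorem in \eqref{bers} gives $[\nu]_0=v$. Moreover, $\Vert\nu\Vert_\infty\le c+O(1/N)<1$ for large $N$. As $\nu=\nu_1$ off the support of $\chi$, it satisfies the Carleson condition. The disk $t\mapsto\Phi_0(t\nu)$ in $T_b$ shows that $k_0(v)\le1$.

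We turn to $T_c$. For $x\in T_c$, the derivative $w_x'$ lies in the Hardy space $H^1$, and $|w_x'|$ is an $A_\infty$-weight on $\mathbb S$ by Lavrentiev's theorem. Hence $|w_x'|\in L^p(\mathbb S)$ for some $p>1$. For $y$ near $x$, the function $\log|w_y'|-\log|w_x'|$ has mean zero and small BMO norm. The H\"older and John--Nirenberg inequalities then show that $\int_{\mathbb S}|w_y'|$ is locally bounded on $T_c$.

Let $\varepsilon>0$. By Aleksandrov, Anderson and Nicolau \cite{AAN}, there is a non-constant inner function $I$ on $\mathbb D$ with
$$
(1-|z|^2)|I'(z)|\le\varepsilon(1-|I(z)|^2).
$$
After composing with a M\"obius transformation, we may assume $I(0)=0$. Set
$$
b(\zeta)=-\log(1-I(\zeta^{-2})),\qquad v=b''.
$$
The imaginary part of $b$ is bounded, so $b\in{\rm BMOA}$ and $v\in\mathcal B$. The Bloch seminorm of $b$ is at most $2\varepsilon$, so $\Vert v\Vert_0\le C\varepsilon$ for an absolute constant $C$. On the other hand, $I$ preserves the Lebesgue measure on $\mathbb S$, and therefore
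\begin{equation}\label{diverge}
\int_{\mathbb S}e^{|b|}\,|d\zeta|\ge\int_{\mathbb S}\frac{|d\zeta|}{|1-\zeta|}=\infty.
\end{equation}

Let $\gamma$ be a holomorphic disk in $T_c$ with $\gamma(0)=0$ and $\gamma'(0)=v/c$. Then $\log w_{\gamma(t)}'=tb/c+O(t^2)$. For fixed $\zeta\in\mathbb D^*$, the function $u(t)=\log|w_{\gamma(t)}'(\zeta)|$ is harmonic and $u(0)=0$. Let ${\rm Av}$ denote the mean over the circle $|t|=1/2$. The formula for the first Fourier coefficient gives
$$
\frac{|b(\zeta)|}{2c}\le2\,{\rm Av}|u|=4\,{\rm Av}\,u^+.
$$
By Jensen's inequality,
$$
\exp\frac{|b(\zeta)|}{8c}\le1+{\rm Av}|w_{\gamma(t)}'(\zeta)|.
$$
The integrals of the right side over $|\zeta|=r$ stay bounded as $r\to1$. Fatou's lemma and \eqref{diverge} yield $c>1/8$. Thus $k_0(v)\ge1/8$ in $T_c$, while $\Vert v\Vert_0\le C\varepsilon$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{chordarc} $(2)$ and $(3)$]
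By Theorem \ref{main}, a biholomorphic map between components of $T_c$ is some $R_h$. It sends a point of $T_b$ into $T_b$, so $h\in{\rm SQS}(\mathbb S)$. This proves (2), and identifies $\Aut(T_c^\circ)$ with
$$
\mathcal G_c=\{h\in{\rm SQS}(\mathbb S):R_h(T_c^\circ)=T_c^\circ\}.
$$
If $h\circ{\rm CQS}={\rm CQS}$, then $R_h(T_c)=T_c$ by \eqref{foliation}. If in addition $[h^{-1}]\in T_c^\circ$, then $h\in\mathcal G_c$. Since $T_v$ is connected, this gives ${\rm SS}(\mathbb S)\subset\mathcal G_c$.

To see that the inclusion is proper, we work on $\mathbb R\cup\{\infty\}$. For $\lambda>0$, let $h_\lambda(s)=\lambda s$ for $s\ge0$ and $h_\lambda(s)=s$ for $s<0$. This extends quasiconformally to the upper half-plane by $z\mapsto\lambda^{\kappa(\arg z)}z$, where $\kappa$ is a smooth function equal to $1$ on $[0,\pi/3]$ and to $0$ on $[2\pi/3,\pi]$. The complex dilatation $\mu_\lambda$ is supported in a fixed sector, so $\lambda\mapsto[h_\lambda]$ is a path in $T_b$ through the origin.

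Let $f=\beta^{-1}\circ w$ be a welding of a chord-arc curve $\mathcal C$. By a M\"obius transformation of the sphere, we arrange that the Riemann map $\beta$ fixes $0$ and $\infty$. Then $h_\lambda\circ f$ is a welding of $W(\mathcal C)$, where $W$ fixes $0$ and $\infty$ and has complex dilatation $\beta_*\mu_\lambda$ on one side of $\mathcal C$ and $0$ on the other. Since $\beta$ is quasisymmetric, there is $\delta\in(0,1)$ such that $W$ is conformal on the disk of radius $\delta|\xi|$ about each finite $\xi\in\mathcal C\setminus\{0\}$. By the Koebe distortion theorem and quasisymmetry, $|W'(\xi)|$ is comparable to $|W(\xi)|/|\xi|$.

Let $J$ be a bounded subarc of $\mathcal C$, and put $r=\max_J|\xi|$. If ${\rm diam}\,J\le\delta r/2$, the distortion theorem bounds the length of $W(J)$ by a constant times its diameter. Otherwise, we sum over dyadic annuli and bound this length by a constant times
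$$
\sum_{j\ge0}{\rm diam}\,W(\{|\xi|\le2^{-j}r\}).
$$
By quasisymmetry, the terms decay geometrically and the first is comparable to ${\rm diam}\,W(J)$. Hence the quasicircle $W(\mathcal C)$ is chord-arc. As $h_\lambda^{-1}=h_{1/\lambda}$, we obtain $h_\lambda\circ{\rm CQS}={\rm CQS}$, and the above path lies in $T_c^\circ$. Thus $h_\lambda\in\mathcal G_c$, although $h_\lambda$ is not symmetric for $\lambda\ne1$.

Finally, suppose that $\mathcal G_c$ is transitive on $T_c^\circ$. Since it contains $\Mob(\mathbb S)$, we have $T_c^\circ=\Mob(\mathbb S)\backslash\mathcal G_c$. We use a connectedness argument similar to that in \cite[Section 3]{WM2}. The right cosets of $\mathcal G_c$ in ${\rm SQS}(\mathbb S)$ partition $T_b$ into right translates of $T_c^\circ$, which are open. Since $T_b$ is connected, $T_c^\circ=T_b$. This contradicts (1).
\end{proof}

\begin{remark}
Theorem \ref{chordarc} identifies $\Aut(T_c^\circ)$ with the stabilizer $\mathcal G_c$, which lies strictly between ${\rm SS}(\mathbb S)$ and ${\rm SQS}(\mathbb S)$. We have not obtained a real-variable description of this group like the one in Theorem \ref{line}.
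\end{remark}

\begin{thebibliography}{99}

\bibitem{AAN} A. B. Aleksandrov, J. M. Anderson and A. Nicolau, Inner functions, Bloch spaces and symmetric measures, Proc. London Math. Soc. 79 (1999), 318--352.

\bibitem{AZ} K. Astala and M. Zinsmeister, Teichm\"uller spaces and BMOA, Math. Ann. 289 (1991), 613--625.

\bibitem{Cu} G. Cui, Integrably asymptotic affine homeomorphisms of the circle and Teichm\"uller spaces, Sci. China Ser. A 43 (2000), 267--279.

\bibitem{EG} C. J. Earle and F. P. Gardiner, Geometric isomorphisms between infinite dimensional Teichm\"uller spaces, Trans. Amer. Math. Soc. 348 (1996), 1163--1190.

\bibitem{EGL1} C. J. Earle, F. P. Gardiner and N. Lakic, Asymptotic Teichm\"uller space, Part I: The complex structure, Contemp. Math. 256 (2000), 17--38.

\bibitem{EGL2} C. J. Earle, F. P. Gardiner and N. Lakic, Asymptotic Teichm\"uller space, Part II: The metric structure, Contemp. Math. 355 (2004), 187--219.

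\bibitem{EK} C. J. Earle and I. Kra, On isometries between Teichm\"uller spaces, Duke Math. J. 41 (1974), 583--591.

\bibitem{EKK} C. J. Earle, I. Kra and S. L. Krushkal, Holomorphic motions and Teichm\"uller spaces, Trans. Amer. Math. Soc. 343 (1994), 927--948.

\bibitem{EMS} C. J. Earle, V. Markovic and D. \v Sari\'c, Barycentric extension and the Bers embedding for asymptotic Teichm\"uller space, Contemp. Math. 311 (2002), 87--105.

\bibitem{FH} J. Fan and J. Hu, Holomorphic contractibility and other properties of the Weil--Petersson and VMOA Teichm\"uller spaces, Ann. Acad. Sci. Fenn. Math. 41 (2016), 587--600.

\bibitem{GL} F. P. Gardiner and N. Lakic, Quasiconformal Teichm\"uller Theory, Math. Surveys Monogr. 76, Amer. Math. Soc., 2000.

\bibitem{HWW} P. Harmand, D. Werner and W. Werner, $M$-Ideals in Banach Spaces and Banach Algebras, Lecture Notes in Math. 1547, Springer, 1993.

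\bibitem{Ki} A. A. Kirillov, K\"ahler structures on $K$-orbits of the group of diffeomorphisms of a circle, Funct. Anal. Appl. 21 (1987), 122--125.

\bibitem{La1} N. Lakic, An isometry theorem for quadratic differentials on Riemann surfaces of finite genus, Trans. Amer. Math. Soc. 349 (1997), 2951--2967.

\bibitem{La2} N. Lakic, Strebel points, Contemp. Math. 211 (1997), 417--431.

\bibitem{Le} L. Lempert, The Virasoro group as a complex manifold, Math. Res. Lett. 2 (1995), 479--495.

\bibitem{Mar} V. Markovic, Biholomorphic maps between Teichm\"uller spaces, Duke Math. J. 120 (2003), 405--431.

\bibitem{Mat} K. Matsuzaki, Teichm\"uller space of circle diffeomorphisms with H\"older continuous derivatives, Rev. Mat. Iberoam. 36 (2020), 1333--1374.

\bibitem{Ro} H. L. Royden, Automorphisms and isometries of Teichm\"uller space, Advances in the Theory of Riemann Surfaces, Ann. of Math. Stud. 66 (1971), 369--384.

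\bibitem{Sh} Y. Shen, VMO-Teichm\"uller space on the real line, Ann. Fenn. Math. 47 (2022), 57--82.

\bibitem{SW} Y. Shen and H. Wei, Universal Teichm\"uller space and BMO, Adv. Math. 234 (2013), 129--148.

\bibitem{TT} L. A. Takhtajan and L.-P. Teo, Weil--Petersson metric on the universal Teichm\"uller space, Mem. Amer. Math. Soc. 183 (2006), no. 861.

\bibitem{WM1} H. Wei and K. Matsuzaki, Strongly symmetric homeomorphisms on the real line with uniform continuity, arXiv preprint, 2022.

\bibitem{WM2} H. Wei and K. Matsuzaki, BMO Teichm\"uller spaces and their quotients with complex and metric structures, arXiv:1811.08785.

\bibitem{WM3} H. Wei and K. Matsuzaki, The VMO-Teichm\"uller space and the variant of Beurling--Ahlfors extension by heat kernel, Math. Z. 302 (2022).

\bibitem{Ya} M. Yanagishita, Teichm\"uller distance and Kobayashi distance on subspaces of the universal Teichm\"uller space, Kodai Math. J. 36 (2013), 209--227.

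\bibitem{Yau} S.-T. Yau, Some function-theoretic properties of complete Riemannian manifold and their applications to geometry, Indiana Univ. Math. J. 25 (1976), 659--670.

\end{thebibliography}

\end{document}
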